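\documentclass[11pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bigO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\bg}{\boldsymbol\gamma}
\newcommand{\bw}{\boldsymbol\omega}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ai}{Ai}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Asymptotics for the partition function in random matrix models\\ with an arbitrary real analytic potential}
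\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the large $N$ expansion of the Hermitian matrix partition function $Z_N(V)$ for every confining real analytic potential $V$, with no assumption on the equilibrium measure. There may be any number of cuts and any number of singular edge, interior and exterior points, of any orders. The expansion of $\log Z_N(V)$ is in fractional powers of $N$ with quasi-periodic coefficients, and we compute it up to and including the constant term. An edge where the density vanishes to order $\alpha-1$ contributes $-\frac1{16\alpha}\log N$ and a constant from the Painlev\'e~I hierarchy. An interior zero contributes the logarithm of a higher order Tracy--Widom distribution at $0$. We also describe the multiple scaling window around any such $V$. The proof uses Riemann--Hilbert analysis along a deformation of $V$ that fixes the support and the filling fractions.
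\end{abstract}

\section{Introduction}

We are interested in the large $N$ behavior of
\begin{equation}\label{ZN}
Z_N(V)=\int_{\R^N}\prod_{i<j}(x_i-x_j)^2\prod_{j=1}^Ne^{-NV(x_j)}dx_j,
\end{equation}
under the sole assumption that
\begin{equation}\label{growth}
V:\R\to\R\ \text{ is real analytic and }\ \lim_{x\to\pm\infty}V(x)/\log|x|=+\infty .
\end{equation}
This includes every polynomial for which the integral converges. The number $Z_N(V)$ normalizes the eigenvalue distribution of the Hermitian ensemble with density proportional to $e^{-N\Tr V(M)}$. To leading order $\log Z_N(V)$ equals $-N^2F_0$, where $F_0$ is the minimum over probability measures of
\[
I_V(\mu)=\iint\log|x-y|^{-1}d\mu(x)d\mu(y)+\int V\,d\mu .
\]
The later terms depend on the shape of the minimizer $\mu_V$, the equilibrium measure. One calls $V$ \emph{regular} if the density of $\mu_V$ is positive inside its support, vanishes like a square root at the endpoints, and the variational inequality is strict off the support. Otherwise $V$ is \emph{singular}.

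The regular case is well understood. For one cut, the expansion was established in \cite{EM,BI,BG1}, and its constant term is given explicitly in \cite{BWW,Ch}. For two-cut regular polynomials, Claeys, Grava and McLaughlin \cite{CGM} found the expansion together with its constant term. For any number of cuts, expansions were proved by Shcherbina \cite{Sh} and, to all orders, by Borot and Guionnet \cite{BG}. Charlier, Fahs, Webb and Wong \cite{CFWW} then extended the explicit formula of \cite{CGM} to all regular $V$.

Regularity is generic \cite{KM}, but the number of cuts can only change at a singular potential. There, the general result of \cite{SS} determines $\log Z_N$ up to $o(N)$, and we know of two results that reach the constant term. Bleher and Its \cite{BI} treated the critical quartic $x^4/4-x^2$ and found the Tracy--Widom distribution. Recently Dai, Du and Lu \cite{DDL} treated a class of even one-cut potentials whose only singular points are the two endpoints. They found a regularized integral from the Painlev\'e~I hierarchy, with error $o(1)$. Both results are in a double scaling limit along a particular deformation. For multicritical models on the unit circle, see \cite{BBW}.

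{\bf Our main result is a complete asymptotic expansion of $\log Z_N(V)$ for every $V$ satisfying \eqref{growth}, regular or not.} Its first terms are
\begin{equation}\label{main}
\begin{split}
\log\frac{Z_N(V)}{N!}={}&-N^2F_0+N\log2\pi-\sum_{p\in\partial J}\frac{\log\big(N\widehat\psi(p)\big)}{16\,\alpha_p}+\log\frac{\theta(N\Omega)}{\theta(0)}\\
&+C(J)+\sum_{p\in\PP}\chi_{\alpha_p}+\bigO(N^{-1/d}).
\end{split}
\end{equation}
Here $J=\bigcup_{j=1}^k[a_j,b_j]$ is the support of $\mu_V$, and the density behaves like $\pi^{-1}\widehat\psi(p)|x-p|^{\alpha_p-1}$ at an endpoint $p$. The vector $\Omega$ records the filling fractions, $\theta$ is a Riemann theta function, and
\[
C(J)=k\,\zeta_{\rm R}'(-1)+\frac k4\log2+\frac18\log\frac{\prod_{i<j}(a_j-a_i)(b_j-b_i)}{\prod_{i,j}|b_j-a_i|},
\]
with $\zeta_{\rm R}$ the Riemann zeta function. The set $\PP$ consists of the endpoints and the singular points. The constant $\chi_{\alpha_p}$ depends only on the order of $p$, and the integer $d$ is determined by the most degenerate point. Precise definitions are in Section~\ref{sec:results}.

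The usual method is to deform $V$, expand the derivative of $\log Z_N$ by Riemann--Hilbert (RH) analysis, and integrate. Near a singular potential this meets two obstacles: the endpoints need not move smoothly, and different singular points live on different scales. We remove the first by joining $V$ to a regular potential through a line segment on which the support and the filling fractions are constant. We remove the second by not expanding the derivative at all. Up to $\bigO(N^{-K})$ for any $K$, it is the exact derivative of a sum of logarithms of local tau functions and of one analytic function that couples them.

Several ingredients come from earlier work. The steepest descent analysis at singular points goes back to \cite{DKMVZ}, and signed equilibrium measures on a fixed support to \cite{CK,CV}. Linear interpolation between potentials with a common support is used in \cite{BG1,BWW}. The link between $Z_N$ and the tau function of \cite{JMU} is from \cite{BEH}. Our coupling function is in the spirit of the Malgrange form \cite{B} and of the Widom constants of \cite{CGL}. For regular $V$, a decomposition into contributions of the branch points is known in the physics literature \cite{Ko}. The regular case of \eqref{main} is an input to our proof.

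\section{Statement of results}\label{sec:results}

\subsection{Equilibrium measures and special points}

By \cite{DKM,DKMVZ}, the support $J=\bigcup_{j=1}^k[a_j,b_j]$ has finitely many components, and
\[
d\mu_V=\psi\,dx,\qquad \psi=\frac1{\pi i}\,h\,\mathcal R_+^{1/2},\qquad \mathcal R(z)=\prod_{j=1}^k(z-a_j)(z-b_j).
\]
Here $h$ is real analytic, and $\mathcal R^{1/2}\sim z^k$ is analytic off $J$. The measure is characterized by the existence of $\ell$ such that
\[
U(x)=V(x)-2\int\log|x-y|\,d\mu_V(y)-\ell
\]
is zero on $J$ and nonnegative on $\R$. The finite set $\PP$ of \emph{special points} has three types of elements \cite{DKMVZ,KM}, each with an order $\alpha_p$:
\begin{itemize}
\item \emph{edges} $p\in\partial J$, where $\pi\psi(x)\sim\widehat\psi(p)|x-p|^{\alpha_p-1}$ with $\alpha_p\in\{\frac32,\frac72,\frac{11}2,\dots\}$;
\item \emph{interior points} $p\in J\setminus\partial J$, where $\psi$ has a zero of order $\alpha_p-1$ with $\alpha_p\in\{3,5,\dots\}$;
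\item \emph{exterior points} $p\notin J$, where $U$ has a zero of order $\alpha_p\in\{2,4,\dots\}$.
\end{itemize}
The order determines the type. A special point is \emph{singular} unless $\alpha_p=\frac32$. We put $d_p=2\alpha_p$ at singular edges and $d_p=\alpha_p$ at the other singular points. We let $d=\max d_p$, with $d=1$ if $V$ is regular.

Let $\omega_p=\mu_V([p,\infty))$ and $\Omega=(\omega_{b_1},\dots,\omega_{b_{k-1}})$. Let $\bw$ be the vector formed by $\Omega$ and the $\omega_p$ of the interior special points. Let $v_1,\dots,v_{k-1}$ be the holomorphic differentials on $y^2=\mathcal R(z)$ with $2\int_{b_i}^{a_{i+1}}v_j=\delta_{ij}$, and set
\[
B_{ij}=2\sum_{l>i}\int_{a_l}^{b_l}v_{j,+},\qquad \theta(x)=\sum_{n\in\mathbb Z^{k-1}}e^{\pi i\,n^TBn+2\pi i\,n^Tx}.
\]
The function $\theta$ is positive on $\R^{k-1}$, and $\theta=1$ if $k=1$. We use the following known result.

\begin{theorem}[\cite{CFWW,CGM,BWW,Ch} for the constant, \cite{BG1,BG} for all orders]\label{thm:regular}
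If $V$ satisfies \eqref{growth} and is regular, then \eqref{main} holds with all $\alpha_p=\frac32$ and $\chi_{3/2}=0$. For every $K$, the error term equals $\sum_{j=1}^{K-1}c_j(N\Omega)N^{-j}+\bigO(N^{-K})$, where the $c_j$ are real analytic and $\mathbb Z^{k-1}$-periodic.
\end{theorem}

\subsection{The local constants}

To each type we attach a set $\Lambda\subset\R$, monomials $\Phi_\beta$, a matrix $\Psi^\infty$, and two numbers $\beta_*,\kappa$. Powers are principal, and $\sigma_3=\operatorname{diag}(1,-1)$.
\begin{itemize}
\item Edge: $\Lambda=(-\infty,0)$; $\Phi_\beta=\frac2\beta\zeta^\beta$ for $\beta=\frac12,\frac32,\dots$; $\Psi^\infty=\zeta^{-\sigma_3/4}\frac1{\sqrt2}\left(\begin{smallmatrix}1&i\\i&1\end{smallmatrix}\right)$; $\beta_*=\frac32$, $\kappa=\frac1{16}$.
\item Interior: $\Lambda=\R$; $\Phi_\beta=\pm\frac{2i}\beta\zeta^\beta$ for $\pm\Im\zeta>0$ and $\beta=1,2,\dots$; $\Psi^\infty=I$ for $\Im\zeta>0$ and $\Psi^\infty=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ for $\Im\zeta<0$; $\beta_*=1$, $\kappa=0$.
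\item Exterior: $\Lambda=\emptyset$; $\Phi_0=1$ and $\Phi_\beta=\frac2\beta\zeta^\beta$ for $\beta=1,2,\dots$; $\Psi^\infty=I$; $\beta_*=0$, $\kappa=0$.
\end{itemize}
A \emph{phase} $\Phi$ is a finite real linear combination of the monomials of one type. The \emph{lens rays} are the rays from $0$ that make a small angle $\pm\vartheta$ with a half-line of $\Lambda$. All contours are oriented from left to right.

\subsubsection*{RH problem for $\Psi$}
\begin{itemize}
\item[(a)] $\Psi$ is a $2\times2$ matrix function, analytic off $\R$ and the lens rays, and bounded near $0$.
\item[(b)] $\Psi_-^{-1}\Psi_+$ equals
\[
\mat01{-1}0\text{ on }\Lambda,\qquad \mat1{e^{-\Phi}}01\text{ on }\R\setminus\Lambda,\qquad \mat10{e^{\Phi}}1\text{ on the lens rays.}
\]
\item[(c)] $G:=\Psi(\Psi^\infty)^{-1}\sim I+G_1\zeta^{-1}+G_2\zeta^{-2}+\cdots$ as $\zeta\to\infty$.
\end{itemize}
By Lemma~\ref{lem:model}, there is a unique solution when $\Phi=\Phi_\alpha+(\text{lower order terms})$ and $\alpha$ is one of the orders listed above. For edges, this is the RH problem for the pole-free solutions of the Painlev\'e~I hierarchy \cite{C}. For interior points and odd phases, it belongs to the Painlev\'e~II hierarchy \cite{CCG}.

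For any phase $\dot\Phi$ of the same type, $L[\dot\Phi]=\frac12\dot\Phi\,\Psi^\infty\sigma_3(\Psi^\infty)^{-1}$ is a matrix polynomial in $\zeta$. The Jimbo--Miwa--Ueno form is
\begin{equation}\label{JMU}
\varpi_\Phi(\dot\Phi)=-[\zeta^{-1}]\Tr\big(G^{-1}G'L[\dot\Phi]\big)=-\tfrac12[\zeta^{-1}]\,\dot\Phi\Tr\big(\Psi^{-1}\Psi'\sigma_3\big),
\end{equation}
where $[\zeta^{-1}]$ extracts a coefficient of the expansion at infinity. The two expressions agree because $\Tr((\Psi^\infty)^{-1}(\Psi^\infty)'\sigma_3)=0$. For the exterior type $\varpi=0$, and we set $\chi_\alpha=0$. For the other two types we set
\begin{equation}\label{chi}
\mathsf h_\alpha(s)=\varpi_{\Phi_\alpha+s\Phi_{\beta_*}}(\Phi_{\beta_*}),\qquad
\chi_\alpha=-\lim_{S\to+\infty}\Big(\int_0^S\mathsf h_\alpha(s)\,ds+\frac\kappa{\beta_*}\log S\Big).
\end{equation}
For odd $\alpha\ge3$, let $\Ai_\alpha(x)=\frac1\pi\int_0^\infty\cos(u^\alpha/\alpha+xu)\,du$. Let $F_\alpha(x)=\det(1-K_\alpha)_{L^2(x,\infty)}$, where $K_\alpha(y,z)=\int_0^\infty\Ai_\alpha(y+u)\Ai_\alpha(z+u)\,du$. Then $F_3$ is the GUE Tracy--Widom distribution, and $F_5,F_7,\dots$ are its higher order analogues \cite{LMS,CCG}.

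\begin{proposition}\label{prop:chi}
The limit in \eqref{chi} exists, and $\chi_{3/2}=0$. For odd $\alpha\geq3$,
\[
\mathsf h_\alpha(s)=\frac d{ds}\log F_\alpha(2^{1-1/\alpha}s)\quad(s\in\R),\qquad \chi_\alpha=\log F_\alpha(0).
\]
\end{proposition}

\subsection{General $V$}

\begin{theorem}\label{thm:main}
Formula \eqref{main} holds for every $V$ satisfying \eqref{growth}. More precisely, let $\mathcal E\subset(0,\infty)$ be the additive semigroup generated by $1$ and the numbers $1/d_p$. There are real analytic functions $c_e$, $e\in\mathcal E$, of period $1$ in each variable, such that for every $K$ the error term in \eqref{main} equals
\[
\sum_{e\in\mathcal E,\ e<K}c_e(N\bw)\,N^{-e}+\bigO(N^{-K}).
\]
\end{theorem}

\begin{remark}
For one cut with two edges of order $\alpha=2m+\frac32$, the coefficient of $\log N$ in \eqref{main} is $-\frac1{4(4m+3)}$, as in \cite{DDL}. For the critical quartic, the additional constant is $\log F_3(0)$, as in \cite{BI}. The exponent $1/d$ cannot be improved in general, see Remark~\ref{rem:sharp}.
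\end{remark}

\subsection{Potentials depending on $N$}\label{sec:Q}

We keep $V$, $J$ and $\PP$ fixed. For a real analytic $Q$, let $\nu_Q$ be the signed measure on $J$ of mass $0$ for which $Q-2\int\log|\cdot-y|\,d\nu_Q(y)$ is constant on $J$. It is found from a scalar RH problem, and its density is a real analytic function divided by $i\mathcal R_+^{1/2}$. Put
\[
\mu^Q=\mu_V+\nu_Q,\qquad g(z)=\int\log(z-x)\,d\mu^Q(x),\qquad \phi^Q=V+Q-2g-\ell^Q,
\]
where $\ell^Q$ is chosen so that $U^Q=\Re\phi^Q|_\R$ vanishes on $J$. Define $\omega_p^Q$ and $\Omega^Q$ from $\mu^Q$ as before. For $p\in\PP$, let
\[
\phi_p^Q(z)=\phi^Q(z)\pm2\pi i\,\omega_p^Q\qquad\text{for }\pm\Im z>0 .
\]
The equation $\phi_p^0=\Phi_{\alpha_p}(\zeta_p)$ defines a conformal map $\zeta_p(z)$ near $p$, real on $\R$. It is decreasing at the points $a_j$ and increasing at the other special points. At an edge, $|\zeta_p'(p)|^{\alpha_p}=\widehat\psi(p)$. For general $Q$ there is a convergent expansion
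\[
\phi_p^Q=\Phi_{\alpha_p}(\zeta_p)+\sum_\beta c_{p,\beta}(Q)\,\Phi_\beta(\zeta_p),
\]
whose coefficients are real and linear in $Q$.

\begin{theorem}\label{thm:scaling}
Let $V$ satisfy \eqref{growth}. Let $Q=Q_N$ tend to $0$ in a finite dimensional space of real analytic functions that are $\bigO(|V|)$ at $\pm\infty$. Suppose that the numbers
\[
s_{p,\beta}=N^{1-\beta/\alpha_p}c_{p,\beta}(Q_N),\qquad p\in\PP,\quad\beta<\alpha_p,
\]
remain bounded, and let $\Xi_p=\sum_{\beta<\alpha_p}s_{p,\beta}\Phi_\beta$. Then
\begin{equation*}
\begin{split}
\log\frac{Z_N(V+Q)}{Z_N(V)}={}&-N^2\int Q\,d\mu_V-\frac{N^2}2\int Q\,d\nu_Q+\log\frac{\theta(N\Omega^Q)}{\theta(N\Omega)}\\
&+\sum_{p\in\PP}\int_0^1\varpi_{\Phi_{\alpha_p}+t\Xi_p}(\Xi_p)\,dt+o(1).
\end{split}
\end{equation*}
\end{theorem}

\begin{remark}
For polynomial $V$, the double scaling windows of \cite{BI,DDL} satisfy the hypothesis, for both signs of the scaling parameter. So does $Q=f/N$ with $f$ fixed. In that case the last sum tends to $0$, and we obtain the Laplace transform of $\Tr f(M)$ without any regularity assumption. We do not treat unbounded $s_{p,\beta}$ (in particular the birth of a cut on the scale $N^{-1}\log N$), non-analytic $V$, or $\beta$-ensembles with $\beta\neq2$.
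\end{remark}

\subsection*{Outline}
Section~\ref{sec:model} studies the model RH problem and proves Proposition~\ref{prop:chi}. Section~\ref{sec:def} constructs the deformation to a regular potential. Section~\ref{sec:RH} contains the RH analysis and the differential identity. In Section~\ref{sec:proofs} we integrate this identity and prove Theorems~\ref{thm:main} and~\ref{thm:scaling}.

\section{The model RH problem}\label{sec:model}

Fix a type and a finite set of exponents $\beta$, and take $\vartheta<\pi/(2\max\beta)$. The $G_r$ do not depend on $\vartheta$. We call a compact set $\mathcal K$ of phases \emph{admissible} if the entries $e^{-\Phi}$ and $e^{\Phi}$ in (b) are $\bigO(e^{-c|\zeta|})$, uniformly on $\mathcal K$, in small sectors around the rays that carry them. The convex hull of an admissible set is admissible.

If $\alpha$ is one of the orders of the given type, then $\Re\Phi_\alpha\ge c|\zeta|^\alpha$ near $\R\setminus\Lambda$ and $\Re\Phi_\alpha\le-c|\zeta|^\alpha$ near the lens rays. The same holds for $\Phi_{\beta_*}$ in the edge and interior cases.

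\begin{lemma}\label{lem:model}
Let $\mathcal K$ be admissible. For $\Phi\in\mathcal K$ the RH problem for $\Psi$ has a unique solution, and $\det\Psi=1$. The expansion in {\rm(c)} is uniform in $\arg\zeta$ and in $\Phi$. The $G_r$ are continuous on $\mathcal K$ and $C^\infty$ on closed line segments in $\mathcal K$. Along such a segment, as formal series,
\begin{equation}\label{Lax}
\dot GG^{-1}=\big[G\,L[\dot\Phi]\,G^{-1}\big]_{<0},
\end{equation}
where $[\,\cdot\,]_{<0}$ keeps the negative powers of $\zeta$. Moreover,
\begin{equation}\label{dilation}
\varpi_\Phi(\zeta\Phi')=-\kappa .
\end{equation}
\end{lemma}

\begin{proof}
For the exterior type, everything follows from the formula
\begin{equation}\label{ext}
\Psi(\zeta)=\mat1{\frac1{2\pi i}\int_\R\frac{e^{-\Phi(x)}}{x-\zeta}dx}01 .
\end{equation}
For the other types we follow \cite[Section 5]{DKMVZ} and \cite{C}. The jumps of $\Psi e^{-\Phi\sigma_3/2}$ are constant and their cyclic product around $0$ is $I$. So they are also the jumps of a sectorwise constant matrix $\mathsf C$. Put $X=\Psi e^{-\Phi\sigma_3/2}\mathsf C^{-1}$ for $|\zeta|<1$, and $X=G$ for $|\zeta|>1$. Then $X$ solves a RH problem normalized at infinity. Its jumps have determinant $1$, are piecewise analytic and consistent at the junctions, and tend to $I$ exponentially fast. The associated singular integral operator is therefore Fredholm of index $0$ \cite{Z,DKMVZ}.

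We show that its kernel is trivial. An element of the kernel gives a row vector that satisfies (a), (b) and is $\bigO(\zeta^{-3/4})$ at infinity. By the Phragm\'en--Lindel\"of principle, $e^\Phi$ is bounded between $\Lambda$ and the lens rays, so we can collapse these rays onto $\Lambda$. We get a bounded row $(y_1,y_2)=\bigO(\zeta^{-3/4})$, analytic off $\R$, with jumps
\[
\mat{e^{\Phi_+}}10{e^{\Phi_-}}\text{ on }\Lambda,\qquad\mat1{e^{-\Phi}}01\text{ on }\R\setminus\Lambda .
\]
On $\Lambda$ we have $\Phi_-=-\Phi_+=\overline{\Phi_+}$. Hence the jump of $y_2(\zeta)\overline{y_1(\bar\zeta)}$ is $|y_{1,-}|^2$ on $\Lambda$ and $e^{-\Phi}|y_1|^2$ elsewhere. Both boundary values integrate to $0$ by Cauchy's theorem, so $y_1=0$. Now $y_2$ continues from the lower half-plane across $(-\infty,0)$ as $e^\Phi y_2$. This continuation is bounded in the half-plane $\pi-\vartheta<\arg\zeta<2\pi-\vartheta$ and is $\bigO(e^{-c|\zeta|})$ on one boundary ray. A nonzero bounded analytic function in a half-plane has a convergent logarithmic integral, so $y_2=0$.

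Thus the operator is invertible for each $\Phi\in\mathcal K$. In $L^2\cap L^\infty$ with any polynomial weight, the jump of $X$ minus $I$ is continuous on $\mathcal K$ and $C^\infty$ on segments. The Cauchy integral representation of $X$ now gives the expansion and the regularity of the $G_r$. Uniformity up to the rays follows by rotating them slightly. Uniqueness and $\det\Psi=1$ follow from Liouville's theorem.

Since $\Psi e^{-\Phi\sigma_3/2}$ is an entire function times $\mathsf C$, the matrices
\[
\dot GG^{-1}-GL[\dot\Phi]G^{-1}\qquad\text{and}\qquad\mathcal A=\Psi'\Psi^{-1}-\tfrac12\Phi'\Psi\sigma_3\Psi^{-1}
\]
are entire of polynomial growth, hence polynomials. The first gives \eqref{Lax}. For the second,
\[
\Tr\mathcal A^2=\Tr(\Psi'\Psi^{-1})^2-\Phi'\Tr(\Psi^{-1}\Psi'\sigma_3)+\tfrac12\Phi'^2 .
\]
Neither $\Tr\mathcal A^2$ nor $\Phi'^2$ has a $\zeta^{-2}$ term. The $\zeta^{-2}$ coefficient of $\Tr(\Psi'\Psi^{-1})^2$ is $\Tr(\sigma_3/4)^2=\frac18$ for an edge and $0$ for an interior point. With \eqref{JMU} this gives \eqref{dilation}.
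\end{proof}

If $\Phi$ is replaced by $\Phi(\cdot/\varepsilon)$ with $\varepsilon>0$, then
\begin{equation}\label{scale}
G(\zeta)\ \text{ is replaced by }\ \Delta\,G(\zeta/\varepsilon)\,\Delta^{-1},
\end{equation}
where $\Delta=\varepsilon^{-\sigma_3/4}$ for an edge and $\Delta=I$ otherwise. The form $\varpi$ is invariant under this rescaling.

\begin{proof}[Proof of Proposition~\ref{prop:chi}]
For $s\ge1$, put $\varepsilon=s^{-1/\beta_*}$ and $u=s^{-\alpha/\beta_*}$. Then $\Phi_\alpha+s\Phi_{\beta_*}=(\Phi_{\beta_*}+u\Phi_\alpha)(\cdot/\varepsilon)$, and \eqref{dilation} gives
\[
\mathsf h_\alpha(s)\,ds=\kappa\,d\log\varepsilon+\varpi_{\Phi_{\beta_*}+u\Phi_\alpha}(\Phi_\alpha)\,du .
\]
The coefficient of $du$ is smooth on $[0,1]$ by Lemma~\ref{lem:model}. So the limit exists, and
\begin{equation}\label{hint}
\int_0^S\mathsf h_\alpha(s)\,ds=-\chi_\alpha-\frac\kappa{\beta_*}\log S+\int_0^{S^{-\alpha/\beta_*}}\varpi_{\Phi_{\beta_*}+u\Phi_\alpha}(\Phi_\alpha)\,du .
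\end{equation}
By \eqref{dilation}, $\mathsf h_{3/2}(s)=-\frac1{24(1+s)}$, so $\chi_{3/2}=0$.

The formula for odd $\alpha$ is essentially contained in \cite{CCG}; we check it in our normalization. Here $G$ has no jump on $\R$. Its jump is $\left(\begin{smallmatrix}1&0\\e^\Phi&1\end{smallmatrix}\right)$ on the upper lens rays and $\left(\begin{smallmatrix}1&-e^\Phi\\0&1\end{smallmatrix}\right)$ on the lower ones. Move these two contours into the open half-planes. For real $\zeta$, write
\[
G_{11}=1+\int_0^\infty f_1(x)e^{-ix\zeta}dx,\qquad G_{12}=\int_0^\infty f_2(x)e^{ix\zeta}dx .
\]
Let $a_s(x)=2^{-1/\alpha}\Ai_\alpha(2^{-1/\alpha}(x+2s))$, and let $\mathsf A$ be the operator on $L^2(0,\infty)$ with kernel $a_s(x+y)$. The Cauchy integral representations of $G_{11}$ and $G_{12}$ become $f_1=-\mathsf Af_2$ and $f_2=-a_s-\mathsf Af_1$. For large $s$ we have $\|\mathsf A\|<1$. Since $L[\Phi_1]=i\zeta\sigma_3$ and $\partial_s\mathsf A^2=-2a_s\otimes a_s$,
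\[
\mathsf h_\alpha(s)=2i(G_1)_{11}=2f_1(0)=2\langle a_s,(1-\mathsf A^2)^{-1}a_s\rangle=\partial_s\log\det(1-\mathsf A^2).
\]
The determinant equals $F_\alpha(2^{1-1/\alpha}s)$ and tends to $1$ as $s\to+\infty$. Hence it equals $\exp(-\int_s^\infty\mathsf h_\alpha)$ for large $s$. Both functions are real analytic on $\R$, so they agree for all $s$.
\end{proof}

\begin{lemma}\label{lem:end}
Let $\alpha$ be the order of a singular edge or of an interior point, and fix $t_0>0$. Define $r_N$ by
\begin{equation}\label{rN}
\int_0^{t_0}\varpi_{N\Phi_\alpha+Nt\Phi_{\beta_*}}(N\Phi_{\beta_*})\,dt=-\chi_\alpha+\frac\kappa\alpha\log N-\frac\kappa{\beta_*}\log(Nt_0)+r_N .
\end{equation}
Then $r_N$, and each coefficient $G_r$ of the phase $N\Phi_\alpha+Nt_0\Phi_{\beta_*}$, has an asymptotic expansion in $N^{-1},N^{-2},\dots$. The same holds for the coefficients $G_r$ of $N\Phi_{3/2}$.
\end{lemma}

\begin{proof}
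For the phase $N\Phi_{3/2}$, the solution is built from Airy functions, and $(\Psi^\infty)^{-1}\Psi$ expands in powers of $(N\zeta^{3/2})^{-1}$. This gives the last claim. For the interior phase $N\Phi_1$, the jumps can be removed explicitly and all $G_r$ vanish.

Let $\Phi^w=Nt_0\Phi_{\beta_*}+wN\Phi_\alpha$ for $w\in[0,1]$. By rescaling, the left side of \eqref{rN} is \eqref{hint} with $S=t_0N^{1-\beta_*/\alpha}$. Thus $r_N=\int_0^1\varpi_{\Phi^w}(N\Phi_\alpha)\,dw$. A rescaling turns $\Phi^w$ into $\Phi_{\beta_*}+wS^{-\alpha/\beta_*}\Phi_\alpha$, and $S^{-\alpha/\beta_*}$ decays like a power of $N$. By Lemma~\ref{lem:model}, the Taylor series at $w=0$ of $G_r$ and of $\varpi_{\Phi^w}(N\Phi_\alpha)$ are therefore asymptotic series as $N\to\infty$, uniformly in $w$.

By \eqref{Lax} and \eqref{JMU}, each Taylor coefficient is a polynomial in $N$ and in the entries of the $G_r$ at $w=0$. So only integer powers of $N$ occur. They are negative, because $r_N\to0$ and, by \eqref{scale}, $G_r\to0$.
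\end{proof}

\section{Deformation to a regular potential}\label{sec:def}

Fix an integer $K\ge1$. With $\alpha_*=\max_{p\in\PP}\alpha_p$, put
\[
\rho=N^{-1/(4\alpha_*)},\qquad M=4\alpha_*(K+3),\qquad \mathcal D_p=\{z:|\zeta_p(z)|<\rho\}.
\]
Then $N\rho^{M-1}\le N^{-K-1}$.

The points of $\PP$ cut $J$ into intervals, and we open a fixed thin lens around each of them. Near $p$, the lens boundaries are the preimages of the lens rays under $\zeta_p$. Since $(\phi^0_\pm)'=\pm2\pi i\psi$ on $J$, we can arrange that $\Re\phi^0<0$ on the lens boundaries except at $\PP$. We fix $x_0$ so large that $\PP$ and the lenses lie in $|z|<x_0-2$.

We consider line segments $V_t=V+Q_t$, with $Q_t$ affine in $t$ on a fixed compact interval. They may depend on $N$. The $Q_t$ must stay in a bounded subset of a fixed finite dimensional space of real analytic functions that are $\bigO(|V|+|x|^m)$ at infinity, for some $m$. We write $\phi,\phi_p,U_t,\omega_p,\ell$ for the objects attached to $Q_t$ in Section~\ref{sec:Q}, and a dot for $\partial_t$.

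\begin{definition}
A segment is \emph{controlled} if the following hold uniformly in $t$ and large $N$.
\begin{itemize}
\item[(A)] For each $p$ there is a phase $\Phi^{(p)}$, affine in $t$, with exponents below $M+2$ and coefficients $\bigO(N)$, such that near $p$
\[
N\phi_p=\Phi^{(p)}(\zeta_p)+\bigO(N|\zeta_p|^M).
\]
For some $\varepsilon=\varepsilon(p,t,N)\le N^{-1/\alpha_p}$, the phase $\Phi^{(p)}(\varepsilon\,\cdot)$ lies in a fixed admissible set. At exterior points we allow it to differ from such a phase by a nonnegative constant.
\item[(B)] Outside the discs $\mathcal D_p$, we have $\Re\phi\le-cN^{-1/4}$ on the lens boundaries and $U_t\ge cN^{-1/4}$ on $\R\setminus J$. Moreover, $U_t(x)\ge U(x)/2$ for $|x|\ge x_0-2$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:interp}
There is a polynomial $W$ with any prescribed real values of
\begin{itemize}
\item the coefficients $c_{p,\beta}(W)$ for $p\in\PP$ and $\beta<M$, subject to $c_{p,1/2}(W)=0$ at edges;
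\item the $\nu_W$-masses of the intervals into which $\PP$ cuts $J$, subject to their sum being $0$.
\end{itemize}
We may require $W$ to have positive leading coefficient and any sufficiently large even degree.
\end{lemma}

\begin{proof}
For a real polynomial $q$, let $d\nu=\frac1{\pi i}q\mathcal R_+^{1/2}dx$ on $J$, and let $W'$ be the polynomial part of $2q\mathcal R^{1/2}$ at infinity. By Liouville's theorem,
\[
W'(z)-2\int\frac{d\nu(x)}{z-x}=2q(z)\mathcal R^{1/2}(z).
\]
So $\nu=\nu_W$, provided that $\nu$ has mass $0$ and $q\mathcal R^{1/2}$ has integral $0$ over each gap. In that case $(\phi^W-\phi^0)'=2q\mathcal R^{1/2}$.

These conditions, the prescribed masses, and the coefficients $c_{p,0}$ at exterior points amount to prescribing $\int q|\mathcal R|^{1/2}dx$ between each pair of consecutive special points. The other coefficients amount to prescribing finitely many derivatives of $q$ at each special point. These functionals are linearly independent distributions of compact support, so they are independent on polynomials. They can therefore take any values, already on polynomials of some degree $n_0$. Consequently their common kernel contains a monic polynomial of every degree above $n_0$. Adding one to $q$ gives the last claim.
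\end{proof}

From now on, $W$ is a polynomial of even degree with positive leading coefficient, for which all masses in Lemma~\ref{lem:interp} vanish and
\begin{equation}\label{W}
\phi_p^{tW}=\Phi_{\alpha_p}(\zeta_p)+t\,\bigO(|\zeta_p|^M)+\begin{cases}t\,\Phi_{\beta_*}(\zeta_p),&p\text{ singular},\\0,&p\text{ a regular edge}.\end{cases}
\end{equation}

\begin{proposition}\label{prop:def}
There is $t_0>0$ such that $V+tW$ is regular for $0<t\le t_0$. Its equilibrium measure is $\mu_V+t\nu_W$, with the same support $J$ and the same $\omega_p$ as $\mu_V$. The segment $V+tW$, $0\le t\le t_0$, is controlled, with
\begin{equation}\label{phases}
\Phi^{(p)}=N\Phi_{\alpha_p}+Nt\Phi_{\beta_*}\quad(p\text{ singular}),\qquad \Phi^{(p)}=N\Phi_{3/2}\quad(p\text{ regular}).
\end{equation}
\end{proposition}

\begin{proof}
Three signs matter: that of the density on $J$, that of $U_t$ off $J$, and that of $\Re\phi$ on the lens boundaries. In a fixed small disc around a singular point, the perturbation $t(\Phi_{\beta_*}+\bigO(|\zeta_p|^M))$ contributes to each of them with the same sign as $\Phi_{\alpha_p}$. Near a regular edge, the perturbation is dominated by $\Phi_{3/2}$. For large $|x|$ we have $U_t\ge U$, because $W\to+\infty$. On the remaining compact sets, the inequalities are strict at $t=0$ and persist for small $t$.

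Thus $\mu_V+t\nu_W$ is a probability measure that satisfies the variational conditions, and (B) holds because $\rho^{\alpha_p}\ge N^{-1/4}$. For $t>0$, \eqref{W} shows that the density vanishes like a square root at each edge and is positive at the interior special points. It also shows that $U_t>0$ at the exterior special points. So $V+tW$ is regular.

For (A), take $\varepsilon=N^{-1/\alpha_p}$ at exterior points and regular edges. At the other points take $\varepsilon=\min(N^{-1/\alpha_p},(Nt)^{-1/\beta_*})$. The rescaled phase then lies in the admissible set $\{a\Phi_{\alpha_p}+b\Phi_{\beta_*}:a,b\ge0,\ \max(a,b)=1\}$.
\end{proof}

\section{Analysis of the RH problem for the orthogonal polynomials}\label{sec:RH}

Throughout this section $V_t=V+Q_t$ is a controlled segment, and
\[
\HH(V_t)=\log\frac{Z_N(V_t)}{N!}+N^2I_{V_t}(\mu^{Q_t}).
\]
Since $\nu_{\dot Q}$ has mass $0$ and $U_t=0$ on $J$,
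\begin{equation}\label{dI}
\partial_tI_{V_t}(\mu^{Q_t})=\int\dot V\,d\mu^{Q_t}.
\end{equation}

\subsection{Transformation $Y\mapsto S$}

Let $Y$ be the Fokas--Its--Kitaev matrix \cite{FIK}. It is analytic off $\R$, has the jump $\left(\begin{smallmatrix}1&e^{-NV_t}\\0&1\end{smallmatrix}\right)$, and behaves like $z^{N\sigma_3}$ at infinity. The one-point function of the eigenvalues is $k_N=\frac1{2\pi i}e^{-NV_t}(Y^{-1}Y')_{21}$, and
\begin{equation}\label{onept}
\partial_t\log Z_N(V_t)=-N\int_\R\dot Vk_N\,dx,\qquad\tfrac12\Tr(Y^{-1}Y'\sigma_3)(z)=\int_\R\frac{k_N(x)}{z-x}dx .
\end{equation}
The second identity holds because both sides vanish at infinity and have the same jump.

Let $T=e^{N\ell\sigma_3/2}Ye^{-N(g+\ell/2)\sigma_3}$. Put $S=T\left(\begin{smallmatrix}1&0\\\mp e^{N\phi}&1\end{smallmatrix}\right)$ in the upper and lower halves of the lenses, and $S=T$ elsewhere.

\subsubsection*{RH problem for $S$}
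\begin{itemize}
\item[(a)] $S$ is analytic off $\R$ and the lens boundaries, and bounded near $\PP$.
\item[(b)] With $\omega(x)=\mu^{Q_t}([x,\infty))$, the jump of $S$ is
\[
\mat01{-1}0\text{ on }J,\qquad\mat{e^{-2\pi iN\omega(x)}}{e^{-NU_t}}0{e^{2\pi iN\omega(x)}}\text{ on }\R\setminus J,\qquad\mat10{e^{N\phi}}1\text{ on the lenses.}
\]
\item[(c)] $S(z)\to I$ as $z\to\infty$.
\end{itemize}
Let $D_p=e^{\pm\pi iN\omega_p\sigma_3}$ for $\pm\Im z>0$. If $p$ is one of the $a_j$, multiply $D_p$ by $\sigma_3$, to account for the reversal of orientation by $\zeta_p$. Near $p$ and in the variable $\zeta_p$, the matrix $SD_p$ then has the jumps of $\Psi$, with $N\phi_p$ in place of $\Phi$.

\subsection{The outer parametrix and the coupling function}

Let $P^\infty$ be the outer parametrix of \cite{DKMVZ}. It has the jump $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ on $J$ and $e^{-2\pi iN\Omega_j\sigma_3}$ on $(b_j,a_{j+1})$. It tends to $I$ at infinity and has at most fourth root singularities at the edges. It has determinant $1$, and it is real analytic and periodic in $N\Omega$. The matrix
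\[
E_p=P^\infty D_p\,\Psi^\infty(\zeta_p)^{-1}
\]
has no jump near $p$ and is $\bigO(|z-p|^{-1/2})$. So it is analytic and invertible in a fixed disc around $p$. Let $\Gamma_p$ be a counterclockwise circle around $p$ in this disc, and let $\Gamma=\bigcup_p\Gamma_p$.

Put $n=2M+2$. For a collection $\bg=(\gamma_{p,r})_{p\in\PP,\,1\le r\le n}$ of traceless matrices, let
\[
\widehat G_p=\exp\sum_{r=1}^n\gamma_{p,r}\,\zeta_p^{-r}.
\]
For $\bg$ in a fixed small ball, the small norm RH problem
\[
\widehat R_{\rm out}=\widehat R_{\rm in}E_p\widehat G_pE_p^{-1}\ \text{ on }\Gamma_p,\qquad\widehat R(\infty)=I,
\]
has a unique solution, which is analytic in $\bg$. Put $A_p=\widehat R_{\rm in}E_p$. Then $A_p^{\pm1}$ are analytic and uniformly bounded inside $\Gamma_p$. The function $\widehat R_{\rm out}$ extends analytically to $\C\setminus\PP$. The matrix $\widehat S=\widehat R_{\rm out}P^\infty$ has the same jumps as $P^\infty$, and near $p$
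\begin{equation}\label{Shat}
\widehat S=A_p\,\widehat G_p\,\Psi^\infty(\zeta_p)\,D_p^{-1}.
\end{equation}

\begin{lemma}\label{lem:F}
There is a function $\FF(\bg)=\FF(\bg;N\bw)$, analytic in $\bg$ near $0$ and real analytic and periodic in $N\bw$, such that $\FF(0)=0$ and
\begin{equation}\label{dF}
d_{\bg}\FF=-\sum_{p\in\PP}\frac1{2\pi i}\oint_{\Gamma_p}\Tr\big(A_p^{-1}A_p'\,d_{\bg}\widehat G_p\,\widehat G_p^{-1}\big)\,dz .
\end{equation}
\end{lemma}

\begin{proof}
We show that the right side is closed. Let $\delta_1,\delta_2$ be coordinate derivatives in $\bg$, and drop the index $p$. On $\Gamma$, put $\xi_i=\delta_i\widehat G\,\widehat G^{-1}$ and $\eta_i=A\xi_iA^{-1}$. Differentiating the jump relation gives $\eta_i=\eta_i^{\rm out}-\eta_i^{\rm in}$. Here $\eta_i^{\rm in}=\delta_iA\,A^{-1}$ is analytic inside $\Gamma$, while $\eta_i^{\rm out}=\delta_i\widehat R_{\rm out}\widehat R_{\rm out}^{-1}$ is analytic outside and vanishes at infinity. We also have
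\[
\delta_i(A^{-1}A')=A^{-1}(\eta_i^{\rm in})'A,\qquad\delta_1\xi_2-\delta_2\xi_1=[\xi_1,\xi_2].
\]
Up to the factor $-\frac1{2\pi i}$, the exterior derivative evaluated on $(\delta_1,\delta_2)$ is therefore
\[
\oint_\Gamma\Tr\big((\eta_1^{\rm in})'\eta_2-(\eta_2^{\rm in})'\eta_1+A^{-1}A'[\xi_1,\xi_2]\big)dz
=\oint_\Gamma\Tr\big(-\eta_1'\eta_2+A^{-1}A'[\xi_1,\xi_2]\big)dz,
\]
by Cauchy's theorem and an integration by parts. The last expression equals $-\oint_\Gamma\Tr(\xi_1'\xi_2)\,dz$. It vanishes, because as functions of $\zeta_p$ the $\xi_i$ are analytic off $0$ and $\bigO(\zeta_p^{-1})$ at infinity.

Radial integration now defines $\FF$. The dependence on $N\bw$ enters only through the $E_p$. These are real analytic in $N\bw$ and periodic up to signs, which cancel.
\end{proof}

\subsection{RH problem for the error, $R$}

Let $\Psi^{(p)}$ and $G^{(p)}$ be the model solutions for the phase $\Phi^{(p)}$. From now on $\bg=\bg(t)$ is defined by $\log G^{(p)}\sim\sum_r\gamma_{p,r}\zeta^{-r}$. In (A) we have $\varepsilon^{1/2}\le\rho^2$. So Lemma~\ref{lem:model}, \eqref{ext} and \eqref{scale} give
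\begin{equation}\label{small}
\gamma_{p,r}=\bigO(\rho^{2r}),\qquad\widehat G_p=I+\bigO(\rho),\qquad G^{(p)}(\zeta_p)=\widehat G_p+\bigO(\rho^{n+1}),
\end{equation}
where the last two estimates hold for $|\zeta_p|\ge\rho$. Define
\[
R=\begin{cases}S\Big(A_p\Psi^{(p)}(\zeta_p)\,e^{(N\phi_p-\Phi^{(p)}(\zeta_p))\sigma_3/2}D_p^{-1}\Big)^{-1}&\text{in }\mathcal D_p,\\ S\,\widehat S^{-1}&\text{elsewhere.}\end{cases}
\]
The matrix in parentheses has the same jumps as $S$ and is bounded at $p$. So $R$ is analytic in the discs, and it has no jump on $J$.

On $\partial\mathcal D_p$, by (A), \eqref{Shat} and \eqref{small}, the jump of $R$ is
\[
I+\bigO(\rho^{n+1})+\bigO(N\rho^{M-1/2})=I+\bigO(N^{-K-1}).
\]
Outside the discs, $\widehat S^{\pm1}=\bigO(\rho^{-1/4})$. By (B), the remaining jumps are therefore $I+\bigO(e^{-cN^{3/4}})$ in $L^1\cap L^\infty$. The Cauchy operators on these contours are bounded uniformly in $N$, so the small norm theory gives
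\begin{equation}\label{R}
R=I+\bigO(N^{-K-1}),\qquad R'=\bigO(N^{-K-1}).
\end{equation}
These estimates hold uniformly on compact sets that avoid $[-x_0+2,x_0-2]$ and the closed lenses. They hold up to the real axis, because there the jump is analytic and the contour can be moved.

\subsection{Differential identity}

Let $\mathcal C$ be a counterclockwise contour in the domain of analyticity of the potentials. It surrounds the lenses and crosses $\R$ only at $\pm x_0$.

\begin{lemma}\label{lem:contour}
Along a controlled segment,
\begin{equation}\label{contour}
\partial_t\HH(V_t)=-\frac N{4\pi i}\oint_{\mathcal C}\dot\phi\,\Tr\big(\widehat S^{-1}\widehat S'\sigma_3\big)\,dz+\bigO(N^{-K}).
\end{equation}
\end{lemma}

\begin{proof}
The first column of $S$ is analytic in $|z|\ge x_0-1$, including at infinity. By \eqref{R} and the maximum principle, it is bounded there. For real $|x|\ge x_0$, it follows that
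\[
k_N=\frac1{2\pi i}e^{-NU_t}(S_{11}S_{21}'-S_{21}S_{11}')=\bigO(e^{-NU/2}).
\]
So this range contributes $\bigO(e^{-cN})$ to $\partial_t\log Z_N$. By \eqref{onept}, the range $|x|<x_0$ contributes $-\frac N{4\pi i}\oint_{\mathcal C}\dot V\Tr(Y^{-1}Y'\sigma_3)\,dz$.

On $\mathcal C$ we have $\Tr(Y^{-1}Y'\sigma_3)=2Ng'+\Tr(S^{-1}S'\sigma_3)$. The term with $g'$ cancels $N^2$ times \eqref{dI}. By \eqref{R}, we may replace $S$ by $\widehat S$ at the cost of $\bigO(N^{-K})$. Finally, $\dot V-\dot\phi=2\dot g+\dot\ell$ is analytic and bounded outside $\mathcal C$, where the trace is analytic and $\bigO(z^{-2})$. So we may replace $\dot V$ by $\dot\phi$.
\end{proof}

\begin{proposition}\label{prop:exact}
Along a controlled segment on which all $\omega_p$ are constant,
\begin{equation}\label{exact}
\partial_t\HH(V_t)=\sum_{p\in\PP}\varpi_{\Phi^{(p)}}(\dot\Phi^{(p)})+\partial_t\FF(\bg(t))+\bigO(N^{-K}).
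\end{equation}
\end{proposition}

\begin{proof}
Both factors of the integrand in \eqref{contour} change sign across $J$. Both are continuous across $\R\setminus(J\cup\PP)$, the first because the $\omega_p$ are constant. So the integrand is analytic inside $\mathcal C$ except at $\PP$, and we can replace $\mathcal C$ by the circles $\partial\mathcal D_p$.

On $\partial\mathcal D_p$ the trace is $\bigO(\rho^{-1})$. Since the estimate in (A) concerns functions affine in $t$, it also gives $N\dot\phi=\dot\Phi^{(p)}+\bigO(N\rho^M)$. Hence we may replace $N\dot\phi$ by $\dot\Phi^{(p)}$. Let $L=L[\dot\Phi^{(p)}]$, a polynomial of degree at most $M+2$ with coefficients $\bigO(N)$. By \eqref{Shat}, the contribution of $p$ is
\begin{equation}\label{two}
-\frac1{2\pi i}\oint\Tr\big(\widehat G_p^{-1}\partial_\zeta\widehat G_p\,L\big)\,d\zeta
-\frac1{2\pi i}\oint_{\partial\mathcal D_p}\Tr\big(A_p^{-1}A_p'\,\widehat G_pL\widehat G_p^{-1}\big)\,dz .
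\end{equation}
The expansions of $\widehat G_p$ and $G^{(p)}$ agree through $\zeta^{-n}$. So the first term is exactly $\varpi_{\Phi^{(p)}}(\dot\Phi^{(p)})$.

For the second term, consider
\[
X(\zeta)=\widehat G_pL\widehat G_p^{-1}-\partial_t\widehat G_p\,\widehat G_p^{-1},
\]
which is analytic in $\C\setminus\{0\}$. By \eqref{Lax}, its Laurent coefficients of $\zeta^{-1},\dots,\zeta^{-M}$ vanish. By \eqref{Lax} and \eqref{small}, $\dot\gamma_{p,r}=\bigO(N\rho^{2r})$, so $X=\bigO(N)$ on $|\zeta|=\rho^2$. Cauchy's estimates then show that, on $|\zeta|=\rho$, the matrix $X$ is a polynomial plus $\bigO(N\rho^{M+1})$. The polynomial does not contribute to \eqref{two}, because $A_p^{-1}A_p'$ is analytic in $\mathcal D_p$.

We may thus replace $\widehat G_pL\widehat G_p^{-1}$ by $\partial_t\widehat G_p\,\widehat G_p^{-1}$ in \eqref{two} and move the contour to $\Gamma_p$. By \eqref{dF}, the sum over $p$ is $\partial_t\FF(\bg(t))$.
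\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Theorem~\ref{thm:scaling}}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\widetilde V=V+t_0W$. Integrating \eqref{exact} along the segment of Proposition~\ref{prop:def} gives
\begin{equation}\label{integrated}
\HH(V)=\HH(\widetilde V)-\sum_{p\in\PP}\int_0^{t_0}\varpi_{\Phi^{(p)}}(\dot\Phi^{(p)})\,dt+\FF(\bg(0))-\FF(\bg(t_0))+\bigO(N^{-K}).
\end{equation}
Theorem~\ref{thm:regular} applies to $\widetilde V$, which has the same $J$ and $\Omega$ as $V$. At a regular edge, $\widehat\psi(p)$ is unchanged and the integral in \eqref{integrated} is zero. The integral is also zero at an exterior point. By \eqref{rN}, an interior point contributes $\chi_{\alpha_p}-r_N$.

At a singular edge, \eqref{W} shows that the edge coefficient of $\widetilde V$ is
\[
t_0|\zeta_p'(p)|^{3/2}=t_0\widehat\psi(p)^{3/(2\alpha_p)}.
\]
The corresponding term of $\HH(\widetilde V)$ combines with \eqref{rN} to give
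\begin{multline*}
-\frac1{24}\log\Big(Nt_0\widehat\psi(p)^{\frac3{2\alpha_p}}\Big)+\chi_{\alpha_p}-\frac{\log N}{16\alpha_p}+\frac{\log(Nt_0)}{24}-r_N\\
=-\frac{\log(N\widehat\psi(p))}{16\alpha_p}+\chi_{\alpha_p}-r_N .
\end{multline*}
This accounts for all the explicit terms of \eqref{main}.

It remains to expand what is left. By Lemma~\ref{lem:end}, the terms $r_N$ and $\bg(t_0)$ have expansions in $N^{-1},N^{-2},\dots$. (At exterior points, $\gamma_{p,r}(t_0)$ is exponentially small by \eqref{ext}.) At $t=0$ the phase is $N\Phi_{\alpha_p}$. By \eqref{scale}, each entry of $\gamma_{p,r}(0)$ is then a constant times a positive integer power of $N^{-1/d_p}$ if $p$ is singular. If $p$ is regular, it is a constant times a positive integer power of $N^{-1}$. Inserting these into the Taylor series of $\FF$ gives the expansion of the theorem up to $\bigO(N^{-K})$. Its coefficients are real analytic and periodic in $N\bw$, and we may take their real parts.

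The polynomial $W$ depends on $K$, so we check that the expansions for different $K$ are consistent. If $c$ is continuous and periodic and $c(N\bw)\to0$, then $c(N\bw)=0$ for all $N$. Indeed, modulo integers, every term of the sequence $N\bw$ is a limit point of that sequence. By induction on $e$, the values $c_e(N\bw)$ are therefore the same for all $K>e$. \qed

\begin{remark}\label{rem:sharp}
By \eqref{integrated}, the error term in \eqref{main} is $\FF(\bg(0))+\bigO(N^{-1})$. So all terms larger than $N^{-1}$ can be computed from \eqref{dF}. For example, let $J=[a,b]$ and suppose that the only singular point is an exterior point $p$. Then $\big((P^\infty)^{-1}(P^\infty)'\big)_{21}=\frac{i(b-a)}{4(z-a)(z-b)}$. By \eqref{ext} and the linear term of $\FF$, the error term is asymptotic to
\[
\frac{b-a}{8\pi(p-a)(p-b)}\int_{p-\delta}^{p+\delta}e^{-NU(x)}dx
\]
for small fixed $\delta>0$. This is of exact order $N^{-1/d}$.
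\end{remark}

\subsection{Proof of Theorem~\ref{thm:scaling}}

Take $K=1$, and fix a norm on the space containing $Q$. By Lemma~\ref{lem:interp}, there are polynomials $W_i$ with $c_{p,\beta}(W_i)=0$ for all $p$ and $\beta<M$, whose mass vectors form a basis of the possible ones. There is also a polynomial $W_0$ for which all these data vanish, of larger even degree and with positive leading coefficient. Put
\[
Q^\sharp=\|Q\|W_0+\sum_i\lambda_iW_i,
\]
where the $\lambda_i=\bigO(\|Q\|)$ are chosen so that $\omega_p^{Q^\sharp}=\omega_p^Q$ for all $p$. Then $Q^\sharp\to0$ and $Q^\sharp\ge-C\|Q\|$ on $\R$. We go from $V$ to $V+Q$ through $\widetilde V$, $\widetilde V+Q^\sharp$ and $V+Q^\sharp$.

\emph{The segments $V+tW$ and $V+Q^\sharp+tW$, $0\le t\le t_0$.} As in Proposition~\ref{prop:def}, both are controlled, with the same phases \eqref{phases} and with constant $\omega_p$. By \eqref{small}, $\FF=o(1)$ on both. Proposition~\ref{prop:exact} gives
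\begin{equation}\label{leg1}
\HH(V+Q^\sharp)-\HH(V)=\HH(\widetilde V+Q^\sharp)-\HH(\widetilde V)+o(1).
\end{equation}

\emph{The segment $\widetilde V+tQ^\sharp$, $0\le t\le1$.} It is controlled, with the phases \eqref{phases} frozen at $t_0$, but now $\Omega=\Omega_t$ moves. Since $\bg=\bigO(N^{-1})$ and $\dot\phi=o(1)$, we may replace $\widehat S$ by $P^\infty$ in \eqref{contour} with error $o(1)$. The Szeg\H o kernel formula for $P^\infty(z_0)^{-1}P^\infty(z)$ (see \cite{KK}, and \cite[Section 8]{CGM} for $k=2$) gives, after differentiation at $z=z_0$,
\[
\Tr\big((P^\infty)^{-1}(P^\infty)'\sigma_3\big)\,dz=-2\sum_{j=1}^{k-1}(\partial_j\log\theta)(N\Omega_t)\,v_j .
\]
Collapse $\mathcal C$ onto $[a_1,b_k]$. The integrand has no jump on $J$, while $\dot\phi_--\dot\phi_+=4\pi i\dot\Omega_j$ on $(b_j,a_{j+1})$. Hence $\partial_t\HH=\partial_t\log\theta(N\Omega_t)+o(1)$, and
\begin{equation}\label{leg2}
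\HH(\widetilde V+Q^\sharp)-\HH(\widetilde V)=\log\frac{\theta(N\Omega^Q)}{\theta(N\Omega)}+o(1).
\end{equation}

\emph{The segment $V+Q^\sharp+t(Q-Q^\sharp)$, $0\le t\le1$.} Here the $\omega_p$ are constant. Let $M_p\in[M,M+2)$ satisfy $M_p\equiv\alpha_p\pmod 2$, and take
\[
\Phi^{(p)}=N\Phi_{\alpha_p}+tN\sum_{\beta<M}c_{p,\beta}(Q)\Phi_\beta+N\Phi_{M_p},\qquad\varepsilon=N^{-1/\alpha_p}.
\]
The last term is absorbed by the error in (A), and it secures the decay of the jumps at infinity. Indeed,
\[
\Phi^{(p)}(\varepsilon\,\cdot)=\Phi_{\alpha_p}+t\,\Xi_p+t\sum_{\alpha_p\le\beta<M}c_{p,\beta}(Q)\,\varepsilon^{\beta-\alpha_p}\Phi_\beta+\varepsilon^{M_p-\alpha_p}\Phi_{M_p}.
\]
We have $c_{p,\beta}(Q)\to0$, and $\varepsilon^{\beta-\alpha_p}|\zeta|^\beta\le|\zeta|^{\alpha_p}+\varepsilon^{M_p-\alpha_p}|\zeta|^{M_p}$ for $\alpha_p\le\beta<M$. So these phases lie in a fixed admissible set, which also contains the phases $\Phi_{\alpha_p}+t\Xi_p$. This gives (A).

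Condition (B) holds near $p$, because $\phi_p=\Phi_{\alpha_p}(\zeta_p)+o(|\zeta_p|^{\alpha_p})$ for $|\zeta_p|\ge\rho$. It holds elsewhere because $Q,Q^\sharp\to0$, $|Q|=o(1)(1+|V|)$ and $Q^\sharp\ge-o(1)$. Proposition~\ref{prop:exact} and the continuity of the $G_r$ now give
\begin{equation}\label{leg3}
\HH(V+Q)-\HH(V+Q^\sharp)=\sum_{p\in\PP}\int_0^1\varpi_{\Phi_{\alpha_p}+t\Xi_p}(\Xi_p)\,dt+o(1).
\end{equation}

Finally, \eqref{dI} gives $I_{V+Q}(\mu^Q)-I_V(\mu_V)=\int Q\,d\mu_V+\frac12\int Q\,d\nu_Q$. Combining this with \eqref{leg1}, \eqref{leg2} and \eqref{leg3} proves the theorem. \qed

\end{document}
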